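\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumitem}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\noi}{\noindent}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\sExt}{\mathcal{E}\!xt}
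\newcommand{\sHom}{\mathcal{H}om}

\newcounter{parasection}[section]
\renewcommand{\theparasection}{\thesection.\arabic{parasection}}
\newcommand{\parasection}[1]{%
  \refstepcounter{parasection}%
  \medskip
  \noindent{\itshape \theparasection. #1.}\quad
}

\begin{document}

\title{Some surfaces with no normal model in $\PP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth complex projective surface embeds in $\PP^5$, and its general projection to $\PP^4$ usually has finitely many non-normal points. We show that these cannot always be avoided by changing the birational model: certain smooth complete intersection surfaces in $\PP^5$ are not birational to any normal surface in $\PP^4$. The same method gives, for every $n$, an $n$-fold having no smooth birational model in $\PP^{2n}$.
\end{abstract}

\maketitle

\setlength{\parskip}{.1in minus .03in}

\section*{Introduction}

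This note determines the smallest projective space in which every complex algebraic surface has a normal birational model. The answer is $\PP^5$.

Any smooth projective surface embeds in $\PP^5$. General projections carry it to a surface in $\PP^4$ with finitely many points at which two sheets cross, and then to a surface in $\PP^3$ with a double curve. As a rule neither image is normal, and one can ask whether a cleverer choice of model would do better. For $\PP^3$ this question \cite{Polizzi}, \cite[Problem 10]{CDFP} was recently answered in the negative by Chen, Lazarsfeld and Moretti \cite{CLM}. Their obstruction comes from hyperplane sections: a normal surface in $\PP^3$ is swept out by smooth plane curves, and they exhibit curves that no smooth plane curve dominates (see also \cite{SV}). This reasoning is not available in $\PP^4$, since every curve embeds in $\PP^3$.

Our first result is that the answer is negative all the same.

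\begin{theoremalpha} \label{Thm.A}
Let $X \subseteq \PP^5$ be the smooth surface defined by
\[
z_1^{e_1} = F_1(x_0,x_1,x_2) \ , \ \ z_2^{e_2} = F_2(x_0,x_1,x_2) \ , \ \ z_3^{e_3} = F_3(x_0,x_1,x_2),
\]
where $F_j$ is a general form of prime degree $e_j$. If $e_1$, $e_2/e_1$ and $e_3/e_2$ are sufficiently large, then no normal surface in $\PP^4$ admits a dominant rational map to $X$. In particular, $X$ has no normal model in $\PP^4$.
\end{theoremalpha}

\noi No restriction is placed on the type of the normal singularities. The surface $X$ is simply connected and of general type, but there are also ruled examples (Remark \ref{Ruled.Remark}).

In dimension $n$ the corresponding question is of interest already for smooth models. Every smooth projective $n$-fold embeds in $\PP^{2n+1}$, and by Barth's theorem \cite{Barth} an irregular one has no smooth model in $\PP^{2n-1}$. In $\PP^{2n}$ the classical obstruction is the double point formula. It rules out particular varieties, for instance abelian varieties of dimension $\ge 3$ \cite{VdV}, but its terms change under blowing up. When $n = 2$, birational obstructions follow from the theorem of Ellingsrud and Peskine \cite{EP} that smooth surfaces in $\PP^4$ not of general type form a bounded family. For $n \ge 3$ the analogous boundedness in $\PP^{2n}$ is, as far as we are aware, still conjectural (cf.\ \cite{Schneider}, \cite{AT}). We show nonetheless that the bound $2n+1$ is birationally optimal.

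\begin{theoremalpha} \label{Thm.B}
For every $n \ge 1$ there is a smooth complete intersection $X \subseteq \PP^{2n+1}$ of dimension $n$ that is not dominated by, and hence not birational to, any smooth subvariety of $\PP^{2n}$.
\end{theoremalpha}

We also confirm an expectation recorded in \cite[Remark 2.3]{CLM}.

\begin{theoremalpha} \label{Thm.C}
For every $c \ge 1$ there is a smooth projective curve $C$ that is not dominated by any normal complete intersection of codimension $\le c$ in a projective space. In particular, $C \times \PP^1$ is not birational to such a complete intersection.
\end{theoremalpha}

We do not know whether ``smooth subvariety'' can be replaced by ``normal subvariety'' in Theorem \ref{Thm.B} when $n \ge 3$. Our method needs a target with very positive canonical bundle, so it gives no information about K3 or abelian surfaces.

The proofs play two inequalities against each other. To a subvariety $V \subseteq \PP^N$ of codimension $c$ we attach numbers $k_1 \le \dots \le k_c$, the successive minima of its conormal bundle. For a normal complete intersection these are the degrees of the equations, so that $\deg V = k_1 \cdots k_c$. The first inequality says that if $V$ is a normal surface in $\PP^4$ or a smooth $n$-fold in $\PP^{2n}$, then $\deg V$ is at most a fixed multiple of $k_1 \cdots k_c$. The second says that if $V$ dominates a tower of $c+1$ heavily ramified cyclic coverings, then $\deg V$ is much larger than $k_1 \cdots k_c$. To prove it we enlarge the graph of the given map step by step, keeping only its equations of lower and lower degree. Each enlargement uses up one storey of the tower. There is room in $\PP^N$ for only $c$ such steps, and at the moment the process breaks down we gain a large factor.

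Several ingredients have antecedents. From \cite{CLM} we take the strategy of using a heavily ramified covering to make a line bundle small compared with the canonical bundle, and then trying to extend the corresponding map to an ambient variety. An observation of Ottem \cite[Remark 2.2]{CLM} shows that for plane curves a count of sections suffices to produce such an extension. Combining the self-intersection formula with the differential of an equation goes back to \cite{EP}, and double point formulas for surfaces with isolated singularities are studied in \cite{CO}. The lemma of \S \ref{Hull.Section} is close to the estimates of Chardin--Philippon \cite{CP} and Walsh \cite{Walsh} for subvarieties of projective and affine space. We need a version that is uniform in the ambient variety, and we obtain it from vanishing theorems in the manner of Esnault and Viehweg \cite{EV}.

The note is arranged as follows. The first inequality occupies \S \ref{Conormal.Section}, where we treat complete intersections and smooth varieties before turning to normal surfaces. In \S \ref{Hull.Section} we construct the enlargements, which we call hulls. Section \ref{Tower.Section} contains the main argument and the proofs of the three theorems. A local statement about adjunction is deferred to Appendix \ref{Appendix}.

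We work over $\CC$, and varieties are reduced and irreducible. One variety \textit{dominates} another if it admits a dominant rational map to it. Line bundles are written additively, and pull-backs are usually suppressed from the notation. The hyperplane class of $\PP^N$ is $H$, and $\deg_L Z = (L^{\dim Z} \cdot Z)$.


\section{Conormal fields and degrees} \label{Conormal.Section}

\subsection{Generalities on conormal fields}

Let $V \subseteq \PP^N$ be a subvariety of dimension $n \ge 1$, codimension $c$ and degree $d$. A \textit{conormal field} of $V$ consists of a projective resolution $\mu : V' \lra V$, a divisor $D$ on $V'$, and a non-zero homomorphism
\[
\OO_{V'}(-D) \lra \mu^* \Omega^1_{\PP^N}
\]
whose image annihilates the tangent space to $V$ at a general point. Its \textit{slope} is the number $(D \cdot H^{n-1})/d \in \frac{1}{d}\ZZ$. The slope does not change on passing to a higher resolution, and it is at least $1$ because $\Omega^1_{\PP^N} \subseteq \OO(-1)^{N+1}$. For example, the differential of a form of degree $k$ vanishing on $V$ is either zero along $V$ or a conormal field of slope $k$.

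We call conormal fields \textit{independent} if they are linearly independent at a general point of $V$. For $1 \le i \le c$, let
\[
k_i \ = \ k_i(V)
\]
be the least number $k$ such that $V$ has $i$ independent conormal fields of slope $\le k$. Choosing them one at a time, we can find $c$ independent conormal fields of slopes at most $k_1, \dots, k_c$ respectively.

If $\Lambda \subseteq \PP^N$ is a general linear space with $\dim (V \cap \Lambda) \ge 1$, then independent conormal fields of $V$ restrict to independent conormal fields of $V \cap \Lambda \subseteq \Lambda$ having the same slopes. Therefore
\begin{equation} \label{Linear.Section}
k_i(V \cap \Lambda) \ \le \ k_i(V).
\end{equation}

\subsection{Complete intersections and smooth varieties}

We begin with two cases in which the conormal bundle is easy to handle.

\begin{lemma} \label{CI.Lemma}
If $V$ is a normal complete intersection, then $d = k_1 \cdots k_c$.
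\end{lemma}

\begin{proof}
Let $d_1 \le \dots \le d_c$ be the degrees of the equations, so that $k_i \le d_i$. A general curve section of $V$ lies in the smooth locus, where the conormal bundle is $\bigoplus \OO(-d_j)$. Restricting to such curves, we see that a conormal field of slope $< d_i$ has no component in $\OO(-d_j)$ for $j \ge i$. So at most $i-1$ such fields are independent, and $k_i = d_i$.
\end{proof}

\begin{proposition} \label{Smooth.Prop}
If $V$ is smooth and $n \ge c \ge 1$, then $d \le c^c \cdot k_1 \cdots k_c$.
\end{proposition}

\begin{proof}
By \eqref{Linear.Section} we may assume that $n = c$. The normal bundle $\NN$ of $V$ is globally generated, and $c_c(\NN) = d^2$ by the self-intersection formula \cite[Corollary 6.3]{Fulton}. Take independent conormal fields of slopes at most $k_1, \dots, k_c$ on a common resolution $\mu : V' \lra V$, and view them as homomorphisms $\mu^* \NN \lra \OO_{V'}(D_i)$. After blowing up further their images are line bundles. Replacing $\OO_{V'}(D_i)$ by this image does not increase the slope, so we may suppose that each $D_i$ is basepoint-free.

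Over a dense open set $U \subseteq V$, both $\mu$ and $\mu^* \NN \lra \bigoplus \OO_{V'}(D_i)$ are isomorphisms. A general section of $\NN$ has $d^2$ simple zeroes, all lying in $U$. These are simple zeroes of a section of the globally generated bundle $\bigoplus \OO_{V'}(D_i)$, and they persist when that section is perturbed to a general one. Hence
\[
d^2 \ \le \ (D_1 \cdots D_c).
\]
Now recall Siu's criterion \cite[Theorem 2.2.15]{PAG}: if $A$ and $B$ are nef classes on a $c$-fold with $(A^c) > c\,(A^{c-1} \cdot B)$, then $A - B$ is big. It shows that $c k_i H - D_i$ is pseudoeffective. As all the classes involved are nef, we can replace $D_i$ by $c k_i H$ one factor at a time, and we get $d^2 \le c^c k_1 \cdots k_c \cdot d$.
\end{proof}

\subsection{Normal surfaces in $\PP^4$}

The next result is the only place where the singularities of a normal surface enter. By working with Euler characteristics of reflexive sheaves, we avoid having to compute the contribution of any individual singular point.

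\begin{proposition} \label{Normal.Prop}
If $S \subseteq \PP^4$ is a normal surface of degree $d$, then $d \le 16 \, k_1 k_2$.
\end{proposition}

\begin{proof}
Let $\NN = \sHom(I_S, \OO_S)$ be the normal sheaf, which is reflexive of rank two. On the smooth locus of $S$ it is a quotient of $T_{\PP^4}$, and its determinant is given there by the Weil divisor $G = K_S + 5H$.

\textit{Step 1: the self-intersection formula.} Being a normal surface, $S$ is Cohen--Macaulay, so $\OO_S$ has local projective dimension two over $\OO_{\PP^4}$. Hence the sheaves $\sExt^i_{\PP^4}(\OO_S, \OO_S)$ vanish for $i > 2$, and for $i = 0, 1, 2$ they are
\[
\OO_S \ \ , \ \ \NN \ \ , \ \ \omega_S \otimes \omega_{\PP^4}^{-1} = \OO_S(G).
\]
The alternating sum of their classes in K-theory is $[\OO_S]^\vee \cdot [\OO_S]$. Since $\operatorname{ch}(\OO_S) = dH^2 + \dots$, Riemann--Roch on $\PP^4$ gives
\begin{equation} \label{Self.Intersection}
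d^2 \ = \ \chi(\OO_S) \, - \, \chi(\NN) \, + \, \chi\big(\OO_S(G)\big).
\end{equation}

\textit{Step 2: if $t$ is a positive integer such that $tH - G$ is linearly equivalent to an effective divisor $R$, then $d \le t k_1$.} Take a conormal field of slope $k_1$. Let $\KK \subseteq \NN$ be the saturated subsheaf of rank one that it annihilates, and put $\QQ = \NN/\KK$. Then $\KK$ is reflexive and $\QQ$ is torsion-free. Away from a finite set, $\QQ$ is a line bundle generated by global sections. So we can choose sections $u, u'$ of $\QQ$, with divisors $B$ and $B'$, such that $B$ has no component in common with $B'$ or with $R$. Comparing determinants gives $\KK \cong \OO_S(G - B)$. Again away from a finite set, the conormal field embeds $\QQ$ in $\OO(D)$, and therefore $(B \cdot H) \le k_1 d$.

Write $\OO_B = \OO_S / \OO_S(-B)$. By normality, multiplication by $u'$ induces an injection $\OO_B \lra \QQ / u\OO_S$. Its cokernel has finite support, so
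\[
\chi(\QQ) \ \ge \ \chi(\OO_S) + \chi(\OO_B).
\]
Similarly, the map $\OO_S(G) \cong \OO_S(tH - R) \lra \OO_B(t)$ has kernel $\OO_S(G-B)$ and cokernel of finite support, so
\[
\chi\big(\OO_S(G)\big) - \chi(\KK) \ \le \ \chi\big(\OO_B(t)\big).
\]
Substituting $\chi(\NN) = \chi(\KK) + \chi(\QQ)$ in \eqref{Self.Intersection}, we find
\[
d^2 \ \le \ \chi\big(\OO_B(t)\big) - \chi(\OO_B) \ = \ t \, (B \cdot H) \ \le \ t k_1 d.
\]

\textit{Step 3: there is such an integer with $t \le 16 k_2$.} Set $\kappa = (G \cdot H)/d$, and let $\Gamma$ be a general hyperplane section of $S$, of genus $g$. Then $2g - 2 = (\kappa - 4)d$, so $\kappa \ge 2$. Two independent conormal fields give an injection of $\det \NN|_\Gamma$ in $\OO_\Gamma(D_1 + D_2)$, so $\kappa \le 2k_2$.

Let $\widetilde{S} \lra S$ be the minimal resolution and $K$ its canonical class, so that $(K \cdot H) = (\kappa - 5)d$. By the cone theorem, the $K$-negative extremal rays of $\widetilde{S}$ are spanned by curves of $K$-degree at least $-3$. By minimality these curves are not contracted in $S$. Hence $K + 3H$ is nef, and from $(K + 3H)^2 \ge 0$ we get $(K^2) \ge -6\kappa d$. Moreover $H^1(\widetilde{S}, -H) = 0$ because $H$ is nef and big. Thus $h^1(\OO_{\widetilde{S}}) \le g$, and $2\chi(\OO_{\widetilde{S}}) \ge 2 - 2g \ge -\kappa d$.

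Now take $\ell = \lceil 5\kappa \rceil$. Riemann--Roch gives
\[
2\chi(\widetilde{S}, \ell H - K) \ = \ 2\chi(\OO_{\widetilde{S}}) + (\ell H - K)(\ell H - 2K) \ \ge \ (\ell^2 - 3\ell\kappa - 13\kappa)\, d \ > \ 0.
\]
Furthermore $H^2(\widetilde{S}, \ell H - K) = 0$, since $(2K - \ell H) \cdot H < 0$. So $\ell H - K$ is effective, and so is its push-forward $\ell H - K_S$. We may therefore take $t = \ell + 5 \le 8\kappa \le 16 k_2$.
\end{proof}


\section{Hulls} \label{Hull.Section}

\subsection{Construction of hulls}

The equations of a given degree satisfied by a variety $V$ may cut out a very unpleasant scheme. The following lemma says that at the cost of a bounded change in the degree, they cut out near the general point of $V$ a smooth variety, whose degree is nearly as small as possible. It will be essential that the constant depends only on the dimension of the ambient space.

\begin{lemma} \label{Hull.Lemma}
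For every $p \ge 1$ and every integer $T$ that is large enough in terms of $p$, the following holds. Let $P$ be a smooth projective variety of dimension $p$, let $L$ be a very ample line bundle on $P$ such that $L - K_P$ is globally generated, and let $V \subseteq P$ be a subvariety. Then there is a subvariety $Y \subseteq P$ containing $V$ such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item there are $\codim Y$ sections of $TL$ that vanish on $Y$ and have independent differentials at a general point of $V$;
\item every section of $L$ that vanishes on $V$ vanishes on $Y$;
\item $\deg_L Y \le T \cdot \deg_L Z$ for every subvariety $Z \supseteq V$, of any dimension.
\end{enumerate}
\end{lemma}

\noi We call any such $Y$ a \textit{hull} of $V$ with respect to $L$.

\begin{proof}
We will use multiplier ideals in the following way. Let $M$ be a positive multiple of $L$, let $\fa$ be a non-zero ideal sheaf with $\fa \otimes M$ globally generated, and let $0 < \lambda \le p$ be rational. For $s \ge p+2$ the class $sM - K_P - \lambda M$ is ample, so Nadel vanishing \cite[\S 9.4]{PAG} gives
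\begin{equation} \label{Nadel}
H^q\big(P, \, \JJ(\fa^\lambda) \otimes sM\big) \, = \, 0 \qquad (q > 0, \ s \ge p+2).
\end{equation}
By Castelnuovo--Mumford regularity, $\JJ(\fa^\lambda) \otimes (2p+2)M$ is then globally generated.

Put $E = 2(p+1)^2 + 1$, and assume that $T \ge E^{p(p+1)} + p$. Let $Z_i$ be the set of common zeroes of the sections of $E^i L$ that vanish on $V$, and let $y_i$ be the largest dimension of a component of $Z_i$ containing $V$. Since $Z_0 \supseteq Z_1 \supseteq \dots$, there is an index $i \le p$ with $y_i = y_{i+1}$. Choose a component $Y$ of $Z_{i+1}$ containing $V$ and having this dimension $y$, and set $M = E^i L$. Then $Y$ is also a component of $Z_i$, and
\begin{equation} \label{Stability}
\text{every section of $EM$ that vanishes on $V$ vanishes on $Y$.}
\end{equation}
This implies (b). Let $\fa$ be the base ideal of the sections of $M$ vanishing on $V$, so that $\fa$ has zero set $Z_i$.

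For (a) we may assume that $\rho = p - y$ is positive. Let $\lambda \le \rho$ be the log canonical threshold of $\fa$ at the generic point of $Y$. Since $Y$ is a component of the zero set of $\fa$, the ideal $\JJ(\fa^\lambda)$ agrees at that point with the ideal of $Y$. Hence $M' = (2p+2)M$ has sections $g_1, \dots, g_\rho$ that vanish on $Y$ and have independent differentials at a general point of $Y$. As $M'$ is very ample, we can find $y+1$ further sections such that the $1$-jets of all $p+1$ are independent at that point. The determinant of these jets is a section of $K_P + (p+1)M'$ that does not vanish on $Y$. Its product with a general section of $M - K_P$ is a section of $EM$, so by \eqref{Stability} it does not vanish on $V$ either. At a point of $V$ where the determinant is non-zero, the $dg_j$ are independent. Multiplying the $g_j$ by a general section of $TL - M'$ gives (a).

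For (c), take $y$ general sections of $L$. They meet $Y$ in $\deg_L Y$ distinct points, none of which lies on another component of $Z_i$. Let $\fb$ be the ideal generated by $\fa$ and by these sections, so that $\fb \otimes M$ is globally generated. The points in question are isolated zeroes of $\fb$, and hence also of $\JJ(\fb^p)$. By \eqref{Nadel} they impose independent conditions on the sections of $EM$. Write $r(Z)$ for the rank of the restriction map $H^0(P, EM) \lra H^0(Z, EM)$. Using \eqref{Stability}, we get for any subvariety $Z \supseteq V$:
\[
\deg_L Y \ \le \ r(Y) \ = \ r(V) \ \le \ r(Z) \ \le \ \deg_{EM} Z + \dim Z \ \le \ T \cdot \deg_L Z.
\]
The next-to-last inequality holds because the degree of a non-degenerate projective variety exceeds its codimension.
\end{proof}

\begin{remark} \label{Containment}
Let $Y$ be a hull of $V$ with respect to $L$, and let $Z \supseteq V$ be a subvariety. If every section of $TL$ vanishing on $V$ also vanishes on $Z$, then $Z \subseteq Y$. Indeed, the sections in (a) cut out $Y$ near a general point of $V$, and $Z$ is irreducible.
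\end{remark}

\subsection{First application: hulls in projective space}

For the rest of the note we fix $N$, together with an integer $T$ for which Lemma \ref{Hull.Lemma} holds in all dimensions $p \le 2N$. For positive quantities $\alpha$ and $\beta$, we write $\alpha \lesssim \beta$ if $\alpha/\beta$ is bounded above by a constant \textit{depending only on $N$}.

Let $V \subseteq \PP^N$ be a subvariety of dimension $n \ge 1$. For $n \le y \le N$ and $a \ge 1$, put
\[
\Phi_y(a) \ = \ a^y \cdot \prod_{i=1}^{N-y} \min\big(a, k_i(V)\big).
\]
Two properties are immediate from the definition. First, $\Phi_y(a)$ is non-decreasing in $y$. Secondly,
\begin{equation} \label{Scaling}
\text{if $\min(a, k_i) \lesssim s$ for all $i \le N-y$, \ then \ } \Phi_y(a) \, \lesssim \, (a/s)^y \, \Phi_y(s).
\end{equation}
The following estimate will be needed later, and its proof is a simple model for the main argument.

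\begin{lemma} \label{Plain.Lemma}
Let $W \subseteq \PP^N$ be a subvariety of dimension $y$ containing $V$, and let $a \ge 1$ be an integer. If every form of degree $a$ vanishing on $V$ vanishes on $W$, then
\[
\Phi_y(a) \ \lesssim \ \deg_{aH} W.
\]
\end{lemma}

\begin{proof}
We use descending induction on $y$, the case $y = N$ being trivial. For each integer $1 \le s \le a/T$, choose a hull $W_s$ of $V$ with respect to $sH$. By Remark \ref{Containment} it contains $W$. Let $\sigma$ be the largest such $s$ with $W_s \ne W$, and put $\sigma = 0$ if there is none. Then either $a < T(\sigma+1)$, or else $W_{\sigma+1} = W$. In the second case the equations of this hull provide $N - y$ independent conormal fields of $V$ of slope $T(\sigma+1)$. So in both cases
\[
\min(a, k_i) \ \le \ T(\sigma+1) \qquad (i \le N-y).
\]
If $\sigma = 0$, it follows that $\Phi_y(a) \lesssim a^y \le \deg_{aH} W$. If $\sigma \ge 1$, then $w = \dim W_\sigma > y$, and by property (b) the inductive hypothesis applies to $W_\sigma$. Together with (c), this gives
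\[
\Phi_y(\sigma) \ \le \ \Phi_w(\sigma) \ \lesssim \ \deg_{\sigma H} W_\sigma \ \lesssim \ \deg_{\sigma H} W.
\]
Now multiply by $(a/\sigma)^y$ and use \eqref{Scaling}.
\end{proof}


\section{A tower of cyclic coverings} \label{Tower.Section}

In this section we show that a subvariety of $\PP^N$ dominating a suitable tower of coverings has degree much larger than $k_1 \cdots k_c$. No hypothesis on its singularities is needed for this. The theorems of the Introduction then follow by comparison with \S \ref{Conormal.Section}.

\parasection{Set-up: the tower} \label{Tower.Setup}
Fix integers $1 \le m \le N$ and $r \ge 1$. Put $M = NT + 2N + 1$, and let $b \ge 4M + N + 2$ be an integer. Set $e_0 = b$, and choose primes $e_1, \dots, e_r$ with
\[
e_j \ \ge \ b \cdot e_{j-1} \qquad (1 \le j \le r).
\]
Let $F_j(x_0, \dots, x_m)$ be forms of degrees $e_j$ defining smooth hypersurfaces in $\PP^m$ that cross normally. For $0 \le j \le r$, define $X_j \subseteq \PP^{m+j}$ by the equations
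\[
z_i^{e_i} \ = \ F_i(x_0, \dots, x_m) \qquad (1 \le i \le j).
\]
By the Jacobian criterion, $X_j$ is a smooth complete intersection of dimension $m$. Forgetting the last coordinate gives cyclic coverings
\[
X_r \lra X_{r-1} \lra \dots \lra X_0 = \PP^m
\]
of degrees $e_r, \dots, e_1$.

Denote by $h$ the hyperplane class on any of the $X_j$, and put $A_j = 2e_j h$. The canonical class of $X_j$ is $\big( \sum_{i=1}^{j} (e_i - 1) - m - 1 \big) h$, and $T_{X_j}(K_{X_j} + mh) = \Omega^{m-1}_{X_j}(m)$ is globally generated. It follows from our choices that the bundles
\begin{equation} \label{GG.1}
A_j - K_{X_j} \ \ , \ \ T_{X_j} \otimes A_j \qquad (0 \le j \le r)
\end{equation}
are globally generated on $X_j$, as are
\begin{equation} \label{GG.2}
A_j - T A_{j-1} \ \ , \ \ K_{X_j} - 2M A_{j-1} \qquad (1 \le j \le r).
\end{equation}
Finally, for an integer $a \ge 1$ write
\[
P_j \, = \, \PP^N \times X_j \ \ , \ \ L_j(a) \, = \, aH + A_j.
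\]
Thanks to \eqref{GG.1}, Lemma \ref{Hull.Lemma} applies to $L_j(a)$ on $P_j$.

\parasection{Statement of the main estimate}
We stress that the constant implied in the next statement does not depend on $b$.

\begin{theorem} \label{Main.Thm}
Let $V \subseteq \PP^N$ be a subvariety of codimension $c < r$ that dominates $X_r$. Then
\[
b \cdot k_1(V) \cdots k_c(V) \ \lesssim \ \deg V.
\]
\end{theorem}

Fix such a $V$, of dimension $n$ and degree $d$, together with a dominant map $V \dra X_r$. Let $V_j \subseteq P_j$ be the closure of the graph of the induced map $V \dra X_j$. Each $V_j$ is birational to $V$ and surjects onto $X_j$.

\parasection{The effect of ramification}
The next lemma is the reason for working with a tower. The point is that the equations of a hull bound its canonical class from above, while a lifting to the next storey bounds the canonical class from below.

\begin{lemma} \label{Ramification.Lemma}
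Let $j \ge 1$, and let $Y \subseteq P_j$ be a subvariety of dimension $y \le N$ that contains $V_j$ and maps birationally onto its image $Y' \subseteq P_{j-1}$. Assume that $Y'$ is a hull of $V_{j-1}$ with respect to $L = L_{j-1}(s)$. Then:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\deg_L Y' \le (2s)^y \, (H^y \cdot Y)$;
\item $k_i(V) \lesssim s$ for all $i \le N - y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A = A_{j-1}$, and let $\rho = N + m - y$ be the codimension of $Y'$. Note that $m \le n \le y$, so $\rho \le N$. Let $g_1, \dots, g_\rho$ be the sections of $TL$ provided by Lemma \ref{Hull.Lemma}(a), and let $v \in V_j$ be a general point. Then $Y'$ is smooth at the image of $v$, so the finite birational map $Y \lra Y'$ is an isomorphism near $v$. By Lemma \ref{Adjunction.Lemma}, wedge product with the $dg_i$ defines a homomorphism
\[
\Omega^y_Y \lra \OO_Y\big(K_{P_{j-1}} + \rho T L\big)
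\]
on all of $Y$, and this is an isomorphism at $v$.

On the other hand, $Y \lra X_j$ is a submersion at $v$, because this is already true of $V_j \lra X_j$. The cotangent space of $Y$ at $v$ is spanned by those of $X_j$ and $\PP^N$, and $\Omega^1_{\PP^N}(2)$ is globally generated. So wedge product with $y - m$ suitable sections of $\Omega^1_{\PP^N}(2)$ gives a homomorphism
\[
\OO_Y\big(K_{X_j} - 2(y-m)H\big) \lra \Omega^y_Y
\]
that is also an isomorphism at $v$. The composition is a section on $Y$ of
\[
K_{P_{j-1}} + \rho T L + 2(y-m)H - K_{X_j}
\]
not vanishing at $v$. Now $L - K_{P_{j-1}}$, $(N - \rho)TL$ and $2NL - 2(y-m)H$ are globally generated, and so is $K_{X_j} - 2MA$ by \eqref{GG.2}. Multiplying by general sections of these four bundles, we arrive at a section on $Y$ of
\[
ML - 2MA \ = \ M(2sH - L)
\]
that does not vanish at $v$.

Thus a multiple of $2sH - L$ is effective both on $Y$ and on $V_j$. Since $H$ and $L$ are nef, the first fact gives (i). The second gives
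\begin{equation} \label{Slope.of.L}
(L \cdot H^{n-1} \cdot V_{j-1}) \ \le \ 2sd.
\end{equation}

For (ii), pass to a resolution of $V_{j-1}$. There the $dg_i$ define a generically injective homomorphism
\[
(\alpha, \beta) : \OO(-TL)^{\oplus \rho} \lra \Omega^1_{\PP^N} \oplus \Omega^1_{X_{j-1}}
\]
whose image annihilates the general tangent space of the graph. By \eqref{GG.1}, $\Omega^1_{X_{j-1}}$ is a subbundle of a direct sum of copies of $A$. So we may regard $\beta$ as a matrix of sections of $TL + A$, of generic rank $q \le m$. By Cramer's rule, its kernel contains $\rho - q \ge N - y$ generically independent vectors whose entries are sections of $q(TL + A)$. Their images under $\alpha$ are independent conormal fields of $V$, with $D = TL + q(TL + A)$. By \eqref{Slope.of.L} they have slope at most $2(N+1)(T+1)s$.
\end{proof}

\parasection{Descending the tower}
We now repeat the proof of Lemma \ref{Plain.Lemma} for the graphs $V_j$, going down one storey each time the dimension goes up. The process can stop in three ways, and each of them yields a factor of $b$.

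\begin{proposition} \label{Descent.Prop}
Let $Y \subseteq P_j$ be a subvariety of dimension $y$ that contains $V_j$ and is generically finite over its image $W \subseteq \PP^N$. Assume that $j > N - y$, and that every section of $L = L_j(a)$ vanishing on $V_j$ vanishes on $Y$. Then
\[
b \cdot \Phi_y(a) \ \lesssim \ \deg_L Y.
\]
\end{proposition}

\begin{proof}
We argue by descending induction on $y \le N$. The inductive hypothesis will be invoked only in a case that cannot occur when $y = N$. Multiplying by general sections of $H$ and $A_j$, we see first that
\begin{equation} \label{Forms.on.W}
\text{every form of degree $\le a$ vanishing on $V$ vanishes on $W$.}
\end{equation}

Let $Y' \subseteq P_{j-1}$ be the image of $Y$. The field $\CC(Y)$ is obtained from $\CC(Y')$ by adjoining an $e_j$-th root, and $e_j$ is prime, so $Y \lra Y'$ has degree $1$ or $e_j$. If the degree is $e_j$, then
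\[
\deg_L Y \ \ge \ a^y (H^y \cdot Y) \ \ge \ b \cdot \deg_{aH} W,
\]
and we conclude by Lemma \ref{Plain.Lemma}. So assume from now on that $Y \lra Y'$ is birational.

Write $L(s) = L_{j-1}(s)$. For each integer $1 \le s \le a/T$, choose a hull $Y_s \subseteq P_{j-1}$ of $V_{j-1}$ with respect to $L(s)$. By \eqref{GG.2}, the bundle $L - T \cdot L(s)$ is globally generated on $P_j$. Hence every section of $T \cdot L(s)$ vanishing on $V_{j-1}$ vanishes on $Y'$, and $Y' \subseteq Y_s$ by Remark \ref{Containment}. Let $\sigma$ be the largest such $s$ with $Y_s \ne Y'$, and put $\sigma = 0$ if there is none. We claim that
\begin{equation} \label{Claim.1}
\min(a, k_i) \ \lesssim \ \sigma + 1 \qquad (i \le N - y)
\end{equation}
and
\begin{equation} \label{Claim.2}
\deg_{L(\sigma+1)} Y' \ \lesssim \ \Big( \frac{\sigma+1}{a} \Big)^{y} \deg_L Y.
\end{equation}
In fact, if $\sigma + 1 \le a/T$ then $Y_{\sigma+1} = Y'$, and both assertions follow from Lemma \ref{Ramification.Lemma}. Otherwise $a/T < \sigma + 1 \le 2a$. Then \eqref{Claim.1} is clear, and \eqref{Claim.2} holds because $2L - L(\sigma+1)$ is nef.

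Suppose that $\sigma = 0$. Since $Y'$ surjects onto $X_{j-1}$ and $L(1)$ is ample,
\[
\deg_{L(1)} Y' \ \ge \ 2e_{j-1} \big( h \cdot L(1)^{y-1} \cdot Y' \big) \ \ge \ b.
\]
So \eqref{Claim.1} and \eqref{Claim.2} give $b \cdot \Phi_y(a) \lesssim b \cdot a^y \lesssim \deg_L Y$, as required.

Suppose then that $\sigma \ge 1$. By \eqref{Claim.1} and \eqref{Scaling} on the one hand, and by \eqref{Claim.2} and Lemma \ref{Hull.Lemma}(c) on the other, we have
\[
\Phi_y(a) \, \lesssim \, (a/\sigma)^y \, \Phi_y(\sigma) \ \ , \ \ \deg_{L(\sigma)} Y_\sigma \, \lesssim \, (\sigma/a)^y \deg_L Y.
\]
It therefore suffices to prove that
\begin{equation} \label{Remaining}
b \cdot \Phi_y(\sigma) \ \lesssim \ \deg_{L(\sigma)} Y_\sigma.
\end{equation}
Let $y^+ = \dim Y_\sigma > y$, and let $Z \subseteq \PP^N$ be the image of $Y_\sigma$, of dimension $z$. If $z = y^+$, then the inductive hypothesis applies to $Y_\sigma \subseteq P_{j-1}$, because $j - 1 > N - y^+$ and $Y_\sigma$ has property (b). This gives \eqref{Remaining}, since $\Phi_y(\sigma) \le \Phi_{y^+}(\sigma)$.

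There remains the case $z < y^+$. The general fibre of $Y_\sigma \lra Z$ is then a positive-dimensional subscheme of $X_{j-1}$, so it has degree at least $b$ with respect to $A_{j-1} = 2e_{j-1}h$. Hence
\[
\deg_{L(\sigma)} Y_\sigma \ \ge \ \big( (\sigma H)^z \cdot A_{j-1}^{\,y^+ - z} \cdot Y_\sigma \big) \ \ge \ b \cdot \deg_{\sigma H} Z.
\]
Let $W_\sigma \subseteq \PP^N$ be a hull of $V$ with respect to $\sigma H$. As $T\sigma \le a$, it contains $W$ by \eqref{Forms.on.W} and Remark \ref{Containment}, so its dimension $w$ is at least $y$. Lemma \ref{Plain.Lemma} and Lemma \ref{Hull.Lemma}(c) now show that
\[
\Phi_y(\sigma) \ \le \ \Phi_w(\sigma) \ \lesssim \ \deg_{\sigma H} W_\sigma \ \lesssim \ \deg_{\sigma H} Z,
\]
and \eqref{Remaining} follows. The induction has at most $N$ steps, so the final constant depends only on $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main.Thm}]
Apply the Proposition with $j = r$ and $Y = V_r$, which is permitted for every $a$ because $r > c = N - n$. For large $a$ we get
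\[
b \cdot a^n \, k_1 \cdots k_c \ \lesssim \ \big( (aH + A_r)^n \cdot V_r \big).
\]
Divide by $a^n$ and let $a \to \infty$. The right-hand side tends to $d$.
\end{proof}

\parasection{Conclusion}
It remains to put the two inequalities together.

\begin{corollary} \label{Main.Cor}
Suppose that $b$ is sufficiently large in terms of $N$. Then $X_r$ is not dominated by any subvariety $V \subseteq \PP^N$ of codimension $c < r$ of one of the following kinds:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item a normal surface in $\PP^4$;
\item a smooth variety of dimension at least $N/2$;
\item a normal complete intersection.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case $\deg V \lesssim k_1 \cdots k_c$. This is trivial if $c = 0$, and otherwise it follows from Proposition \ref{Normal.Prop}, Proposition \ref{Smooth.Prop} and Lemma \ref{CI.Lemma} respectively. If $V$ dominates $X_r$, Theorem \ref{Main.Thm} then gives $b \lesssim 1$.
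\end{proof}

Theorem \ref{Thm.A} is case (i) with $(N, m, r) = (4, 2, 3)$. For Theorem \ref{Thm.B}, take $(N, m, r) = (2n, n, n+1)$. A subvariety of $\PP^{2n}$ dominating $X_{n+1} \subseteq \PP^{2n+1}$ has dimension at least $n$, so case (ii) applies. For Theorem \ref{Thm.C}, take $(N, m, r) = (c+1, 1, c+1)$ and $C = X_{c+1}$. If a normal complete intersection of codimension $\le c$ dominates $C$, then so does its general curve section. This is a smooth curve that we may view as a complete intersection in $\PP^{c+1}$, contrary to case (iii).

\begin{remark} \label{Ruled.Remark}
Taking $(N, m, r) = (4, 1, 3)$ gives a curve $C$ that no normal surface in $\PP^4$ dominates. General hyperplane sections of a normal variety are normal \cite{Seidenberg}. Hence no variety of dimension $n \ge 2$ dominating $C$, for example $C \times \PP^{n-1}$, has a normal model in $\PP^{n+2}$. Similarly, $(N, m, r) = (2n, 1, n+1)$ gives a curve $C$ such that $C \times \PP^{n-1}$ has no smooth model in $\PP^{2n}$.
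\end{remark}

\begin{remark}
The hypothesis $c < r$ cannot be relaxed, since $X_r$ is itself a smooth complete intersection of codimension $r$. Nor can normality be weakened in Theorem \ref{Thm.A} to the requirement that the singularities be isolated, as one sees from a general projection of $X$ to $\PP^4$.
\end{remark}


\appendix

\section{Adjunction along a finite birational map} \label{Appendix}

We prove here the regularity statement used in Lemma \ref{Ramification.Lemma}. It is a form of the classical fact that Jacobians lie in the conductor; compare \cite{LS}. We write $\Omega^y_Y$ for the $y$-th exterior power of the sheaf of K\"ahler differentials.

\begin{lemma} \label{Adjunction.Lemma}
Let $P$ be a smooth variety, let $Y' \subseteq P$ be a subvariety of dimension $y$ and codimension $\rho$, and let $Y \lra Y'$ be a finite birational morphism of varieties. Let $g_1, \dots, g_\rho$ be sections of a line bundle $B$ on $P$ that vanish on $Y'$. Then the rule
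\[
\eta \ \longmapsto \ \eta \wedge dg_1 \wedge \dots \wedge dg_\rho,
\]
which makes sense at the generic point of $Y$, defines a homomorphism $\Omega^y_Y \lra \OO_Y(K_P + \rho B)$.
\end{lemma}

\begin{proof}
The question is local on $P$, so we may assume that $P$ is affine and $B$ is trivial. Then $Y$ is affine, and it suffices to show that the displayed expression is regular when $\eta$ is a global section of $\Omega^y_Y$. Let $I$ be the ideal of $Y'$. The expression depends $\OO_{Y'}$-multilinearly on the classes of the $g_i$ in $I/I^2$. So it is enough to treat the case in which the $g_i$ are general $\CC$-linear combinations of a fixed finite set of generators of $I$. They then define a complete intersection $Z \subseteq P$ of pure dimension $y$, which has $Y'$ as a component and is smooth at the generic point of $Y'$.

We use two standard facts from duality theory \cite{Hartshorne}. First, the dualizing sheaf $\omega_Z$ is isomorphic to $\OO_Z(K_P)$, by an isomorphism given on the smooth locus, up to sign, by wedge product with $dg_1 \wedge \dots \wedge dg_\rho$. Secondly, if $\widetilde{Y}$ is a resolution of $Y$ and $\pi : \widetilde{Y} \lra Z$ is the resulting proper map, there is a trace map $\pi_* \omega_{\widetilde{Y}} \lra \omega_Z$ which is the natural identification at the generic point of $Y'$. Now $\eta$ pulls back to a regular $y$-form on $\widetilde{Y}$. Its trace is a regular section of $\OO_Z(K_P)$, and the restriction of this section to $Y'$ is $\pm\, \eta \wedge dg_1 \wedge \dots \wedge dg_\rho$.
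\end{proof}


\begin{thebibliography}{99}
\setlength{\parskip}{0pt}

\bibitem{AT} M. Aprodu and M. Toma, \textit{Boundedness for some rationally connected threefolds in $\PP^6$}, arXiv:1407.6540.

\bibitem{Barth} W. Barth, \textit{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. \textbf{92} (1970), 951--967.

\bibitem{CO} F. Catanese and K. Oguiso, \textit{The double point formula with isolated singularities and canonical embeddings}, arXiv:1902.04342.

\bibitem{CP} M. Chardin and P. Philippon, \textit{R\'egularit\'e et interpolation}, J. Algebraic Geom. \textbf{8} (1999), 471--481.

\bibitem{CLM} N. Chen, R. Lazarsfeld and F. Moretti, \textit{Surfaces without normal models in $\PP^3$}, arXiv:2612.45570.

\bibitem{CDFP} C. Ciliberto, Th. Dedieu, F. Flamini and R. Pardini (eds.), \textit{Open problems}, Boll. Unione Mat. Ital. \textbf{11} (2018), 5--11.

\bibitem{EP} G. Ellingsrud and C. Peskine, \textit{Sur les surfaces lisses de $\PP_4$}, Invent. Math. \textbf{95} (1989), 1--11.

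\bibitem{EV} H. Esnault and E. Viehweg, \textit{Sur une minoration du degr\'e d'hypersurfaces s'annulant en certains points}, Math. Ann. \textbf{263} (1983), 75--86.

\bibitem{Fulton} W. Fulton, \textit{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem{Hartshorne} R. Hartshorne, \textit{Residues and Duality}, Lecture Notes in Math. \textbf{20}, Springer, 1966.

\bibitem{PAG} R. Lazarsfeld, \textit{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem{LS} J. Lipman and A. Sathaye, \textit{Jacobian ideals and a theorem of Brian\c{c}on--Skoda}, Michigan Math. J. \textbf{28} (1981), 199--222.

\bibitem{Polizzi} F. Polizzi, \textit{Surfaces in $\PP^3$ with isolated singularities}, MathOverflow question 32938 (2010).

\bibitem{Schneider} M. Schneider, \textit{Boundedness of low-codimensional submanifolds of projective space}, Internat. J. Math. \textbf{3} (1992), 397--399.

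\bibitem{Seidenberg} A. Seidenberg, \textit{The hyperplane sections of normal varieties}, Trans. Amer. Math. Soc. \textbf{69} (1950), 357--386.

\bibitem{SV} G. Smith and I. Vogt, \textit{Low degree points on curves}, Int. Math. Res. Not. (2022), 422--445.

\bibitem{VdV} A. Van de Ven, \textit{On the embedding of abelian varieties in projective spaces}, Ann. Mat. Pura Appl. \textbf{103} (1975), 127--129.

\bibitem{Walsh} M. N. Walsh, \textit{The polynomial method over varieties}, Invent. Math. \textbf{222} (2020), 469--512.

\end{thebibliography}

\end{document}
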